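\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
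\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Optimal $p$-adic estimates of Artin $L$-functions on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal ``Newton over Hodge'' bound for Artin $L$-functions on curves over finite fields. Let $Y\to X$ be a Galois cover of curves in characteristic $p$ and let $\rho$ be a representation of its group. The prime, the group and the ramification are arbitrary. We construct a polygon from the genus of $X$ and the local monodromy, and we prove that the Newton polygon of $L(\rho,s)$ lies above it. We then prove that the bound is attained, by a cover in which each of the given local monodromies is repeated the same number of times. For characters no repetition and no change of genus is needed. In particular, the Newton polygon of a generic character of $p$-power order is a concatenation of local polygons.
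\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be any prime and let $q$ be a power of $p$. Let $\pi:Y\to X$ be a Galois cover of smooth, proper, geometrically connected curves over $\F_q$. We write $G$ for its group and $g$ for the genus of $X$. A representation $\rho$ of $G$ has an Artin $L$-function
\[
L(\rho,s)=\prod_{x\in |X|}\det\big(1-s^{\deg x}\,\mathrm{Frob}_x \mid \rho^{I_x}\big)^{-1}.
\]
It is a polynomial when $\rho^G=0$, and in general we consider its numerator. Weil's theorems give the absolute values of the reciprocal roots at all places not above $p$. The valuations at $p$ vary with the cover. They are recorded by the $q$-adic Newton polygon, which we denote by $NP(Y,\rho)$ or $NP(\rho)$.

When $\rho$ is a character and $p\geq 3$, Kramer-Miller \cite{KM1,KM2} proved that $NP(\rho)$ lies above a Hodge polygon built from $g$, the Swan conductors and the tame exponents. His bound is usually not attained, and he asked for the Newton polygon of a generic character with given genus and monodromy \cite[\S 1.3]{KM2}. Behind this is a more general question. How much does the local monodromy of an arbitrary Artin representation say about its slopes?

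In this article we prove a Newton over Hodge theorem for all Artin representations, and we show that the bound cannot be improved.

\subsection{Statement of main results}\label{ss:main}

Slopes do not change when $q$ is increased, so we work over $k=\overline{\F}_p$. We take $\rho$ to be a representation over a totally ramified finite extension $E$ of $\Q_p$. This loses nothing. Every representation of $G$ is defined over an unramified extension of some $E=\Q_p(\mu_{p^r})$, and restricting scalars to $E$ only multiplies the multiplicity of each slope by the degree of that extension. We identify a polygon with its multiset of slopes and write $\succeq$ for ``lies above''.

The \emph{local monodromy} at $Q\in X$ is the product $K_Q=\prod_{y\mapsto Q}K_y$ of the local fields of $Y$ above $Q$, viewed as a topological $k$-algebra with an action of $G$. Let $\Lambda\subset\rho$ be a $G$-stable $\cO_E$-lattice. In \S\ref{ss:local} we attach to each branch point $Q$ a finite multiset
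\[
S_Q(\Lambda)\subset (0,1)\cap\Q .
\]
Here is the construction in brief. Fix $y$ above $Q$, with inertia group $I$ and maximal ideal $\fm\subset K_y$. Choose an open $k[I]$-submodule $\fa\subset\fm$ that is projective and closed under multiplication. Let $\cO_t$ be the valuation ring obtained from the Dieudonn\'e ring $\D$ by giving $F$ valuation $t$ and $V$ valuation $1-t$. The length of
\[
\big(\Lambda\otimes\cO_t\otimes_{\D}W(\fm)/W(\fa)\big)^{I}
\]
is a concave piecewise linear function of $t$, and $S_Q(\Lambda)$ is the multiset of its break points. It depends only on the actions of $I$ on $K_y$ and on $\Lambda$.

\begin{theorem}\label{thm:lattice}
There are integers $a_0,a_1\geq 0$ such that the polygon
\[
HP(\Lambda)=\{\underbrace{0,\dots,0}_{a_0}\}\sqcup\{\underbrace{1,\dots,1}_{a_1}\}\sqcup\bigsqcup_Q S_Q(\Lambda)
\]
has the same endpoints as $NP(\rho)$. We have $NP(\rho)\succeq HP(\Lambda)$.
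\end{theorem}

The integer $a_0$ is given by the Riemann--Roch theorem (Remark \ref{rem:a0}). Different lattices give different bounds. To get the best bound we replace lattices by a larger family of valuations and optimize over it. This gives a polygon $HP(Y,\rho)$, or $HP(\rho)$, defined by \eqref{eq:h} and \eqref{eq:HP} below. We say that a $G$-cover $Y'\to X'$ has \emph{multiplicity $m$} if its list of local monodromies at the branch points consists of $m$ copies of the list for $Y\to X$. Our main result is the following.

\begin{theorem}\label{thm:main}
The polygon $HP(\rho)$ depends only on $\rho$, the genus $g$ and the local monodromy, and it has the following properties.
\begin{enumerate}
\item For every $\Lambda$ we have $NP(\rho)\succeq HP(\rho)\succeq HP(\Lambda)$, with the same endpoints. If the reduction $\overline{\Lambda}$ is absolutely irreducible, then $HP(\rho)=HP(\Lambda)$.
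\item If $Y'$ has multiplicity $m$, the slopes of $HP(Y',\rho)$ in $(0,1)$ are those of $HP(Y,\rho)$, each repeated $m$ times.
\item There is an $m\geq1$ such that for every sufficiently large $g'$, some connected $G$-cover $Y'$ of a curve of genus $g'$ over $\overline{\F}_p$ has multiplicity $m$ and satisfies
\[
NP(Y',\rho)=HP(Y',\rho).
\]
\end{enumerate}
\end{theorem}

In many cases the local monodromy need not be repeated.

\begin{theorem}\label{thm:one}
\begin{enumerate}
\item Suppose that $\rho$ comes from a character. Then the equality in Theorem \ref{thm:main} holds for a cover with $m=1$ and $g'=g$.
\item Suppose that $\overline\Lambda$ is absolutely irreducible and has no nonzero invariant skew-symmetric form. Then one may take $m=1$ in Theorem \ref{thm:main}.
\end{enumerate}
\end{theorem}

Newton polygons rise under specialization. Thus $HP(\rho)$ is the generic Newton polygon in any irreducible family with constant local monodromy that contains one of these covers.

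For characters of $p$-power order the result can be stated without new definitions. Let $\psi$ be such a character and let $\psi_Q$ be its restriction to the local field of $X$ at $Q$. A uniformizer $u$ at $Q$ determines the Katz--Gabber extension of $\psi_Q$, which is a character on $\mathbb{P}^1$ ramified only at $u=0$ (see \cite{KatzLG}).

\begin{corollary}\label{cor:char}
Let $\psi$ be a nontrivial character of $p$-power order ramified at $b$ points. As the uniformizer varies, there is a lowest Newton polygon among the Katz--Gabber extensions of $\psi_Q$, and it equals $S_Q(\psi)$. We have
\[
NP(\psi)\succeq\{\underbrace{0,\dots,0}_{g-1+b}\}\sqcup\{\underbrace{1,\dots,1}_{g-1+b}\}\sqcup\bigsqcup_Q S_Q(\psi).
\]
Equality holds for some character, on a curve of genus $g$, with the same local characters as $\psi$.
\end{corollary}

\begin{remark}
By Theorem \ref{thm:one}, the polygon $HP(\rho)$ of a character lies above the polygon of \cite{KM2}. In the situation of Corollary \ref{cor:char}, Liu and Wei \cite{LW} showed that the Newton polygons on $\mathbb{P}^1$ lie above $\{1/s_Q,\dots,(s_Q-1)/s_Q\}$, where $s_Q$ is the Swan conductor. So the corollary gives a new proof of Kramer-Miller's theorem for these characters, and it transfers every sharper estimate on the affine line to all curves.
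\end{remark}

\begin{remark}
The earlier results on sharpness that we know of concern abelian covers. Booher and Pries \cite{BP} constructed Artin--Schreier covers attaining the bound of \cite{KM1} under congruence conditions. Kramer-Miller and Upton \cite{KMU} proved that, for characters of $p$-power order on an ordinary curve, contact with the bound of \cite{KM2} at a vertex is a local condition. The generic polygon for polynomials was found for large $p$ by Zhu \cite{Zhu} and by Blache and F\'erard \cite{BF}. For tame abelian covers of $\mathbb{P}^1$, see Bouw \cite{Bouw}, Lin, Mantovan and Singhal \cite{LMS}, and Blache \cite{Blache}.
\end{remark}

\begin{example}
The lattice cannot be ignored. Let $p=2$, let $G$ be the symmetric group on $r\geq5$ letters with $r$ odd, and let $\Lambda$ be the root lattice $A_{r-1}\otimes\Z_2$ twisted by the sign. Suppose there are $b>0$ branch points, and that each inertia group $I$ is generated by a transposition and has ramification break $3$. Then $\Lambda|_I\cong\Z_2[I]\oplus\mathrm{sgn}^{\oplus(r-3)}$. The Katz--Gabber cover of $\mathrm{sgn}$ is a supersingular elliptic curve. By Proposition \ref{prop:local} and Corollary \ref{cor:char},
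\[
HP(\Lambda)=\{0,1\}^{\times(r-1)(g-1+b)}\sqcup\{\tfrac12\}^{\times 2(r-3)b}.
\]
Since $\overline\Lambda$ is absolutely irreducible, this bound is attained for suitable $g$ and $b$. On the other hand $\rho|_I\cong 1\oplus\mathrm{sgn}^{\oplus(r-2)}$. Adding up the slope sets of these characters would predict at least $2(r-2)b$ slopes in $(0,1)$, which is false.
\end{example}

\subsubsection{Newton polygons of Galois covers of curves}

The Newton polygon $NP_Y$ of the curve $Y$ is $NP(Y,\Q_p[G])$. The Riemann--Hurwitz formula computes its length from local data. When $G$ is a $p$-group, the Deuring--Shafarevich formula computes its slope zero part from local data and the $p$-rank of $X$. Theorem \ref{thm:main} gives the corresponding statement for all slopes and all groups.

\begin{corollary}
We have $NP_Y\succeq HP(Y,\Q_p[G])$. For every finite group and every list of local monodromies coming from a $G$-cover, equality holds for some connected $G$-cover with a multiple of that list.
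\end{corollary}

\subsection{Outline of proof}

We use Witt vector cohomology in place of Dwork operators, so no lift of Frobenius is needed.

\paragraph{The gap as a length.}
Fix an irrational $t\in(0,1)$. The Legendre transform of the Newton polygon at $t$ can be read from the length of a module over $\cO_t$. We modify $H^1(Y,W\cO_Y)$ at the branch points to make it cohomologically trivial for $G$. The modification is a submodule, and its invariants are the local terms. What is left is the image of the trace of $G$. Its length $\delta\geq0$ is exactly the gap between the Newton and Hodge polygons (Theorem \ref{thm:gap}). This identity is analogous to the formulas that express the dimension of a Tate--Shafarevich group through slopes \cite{Ulmer,LLSTT}.

\paragraph{Choosing the valuation.}
The gap $\delta$ vanishes if a certain complex of $k$-vector spaces is acyclic. The complex is built from exact differentials on $Y$, with local conditions at the branch points. A subobject of positive Euler characteristic prevents acyclicity, but it also shows how to improve the valuation on $\rho$. So the best valuation is semistable. This step follows the pattern of Langton's argument \cite{Langton} and of Hirai's min--max theorem for Dieudonn\'e determinants \cite{Hirai}.

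\paragraph{Deforming the cover.}
It remains to find a cover for which the complex is acyclic. We attach handles to $Y$ and compute their effect to first order, as in Fay's variational formulas \cite{Fay}. Handles between several copies of a cover produce the ``blow-ups'' of a space of matrices. The theorem on non-commutative rank \cite{FR,IQS} computes the generic rank of these, and an induction finishes the proof.

\subsection{Further remarks}

For non-abelian $G$ one cannot expect to keep the genus fixed. If $\pi$ is \'etale then $HP(\rho)$ has only the slopes $0$ and $1$, while Raynaud \cite{Raynaud} found non-ordinary \'etale covers of the generic curve. Our proof gives no useful bound for $m$ or $g'$. Also, although $S_Q(\Lambda)$ is computed from the minors of one finite matrix, we do not have a closed formula for it in terms of ramification breaks. For fixed Swan conductors, Kramer-Miller's question is therefore reduced to a local problem rather than answered by a formula.

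\section{Notation}

\subsection{Conventions}\label{ss:conv}

From now on $k$ is any algebraically closed field of characteristic $p$. Let $W=W(k)$, with Frobenius $\sigma$. Put $e=[E:\Q_p]$ and $\breve E=E\otimes_{\Z_p}W$, with valuation $v$ normalized by $v(p)=1$. We write $n=\dim_E\rho$ and $\breve\rho=\breve E\otimes_E\rho$, and we let $\sigma$ act on $\breve\rho$ through $W$.

The group $G$ acts diagonally on tensor products, and $\Tr$ denotes the sum of its elements. If a $G$-module is cohomologically trivial, then its $H^1$ vanishes and $\Tr$ identifies its coinvariants with its invariants. Projective $k[G]$-modules are injective, so the quotient of one by another is projective.

For a polygon $\Pi$ with slopes $\lambda\in[0,1]$ we put
\[
\Pi^*(t)=\sum_\lambda (t-\lambda)_+ ,\qquad 0\leq t\leq1,\qquad x_+=\max(x,0).
\]
Then $\Pi^*(1)$ is the length of $\Pi$ minus its height. If $\Pi_1$ and $\Pi_2$ have the same endpoints, then $\Pi_1\succeq\Pi_2$ if and only if $\Pi_1^*\leq\Pi_2^*$. Comparing derivatives at $0$ and $1$ gives the following.

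\begin{lemma}\label{lem:legendre}
Let $f$ be a convex piecewise linear function on $[0,1]$ with integer slopes. Assume $f\geq\Pi^*$, with equality at $0$ and $1$. Then $f=\Pi_1^*$ for a unique polygon $\Pi_1$ with the same endpoints as $\Pi$, and $\Pi\succeq\Pi_1$.
\end{lemma}

\subsection{Definitions of rings}

Let $\D=W[[V]][F]$, with $Fa=\sigma(a)F$, $aV=V\sigma(a)$ and $FV=VF=p$. It acts on $W(A)$ for every commutative $k$-algebra $A$, with or without unit. Put $\D_E=E\otimes_{\Z_p}\D=\cO_{\breve E}[[V]][1/p,1/V]$. For an irrational $t<1$ define
\[
\cK_t=\Big\{\sum_{i\in\Z}F^ia_i \ \Big|\ a_i\in\breve E,\ \lim_{|i|\to\infty}v(a_i)+it=\infty\Big\},\qquad v_t\Big(\sum F^ia_i\Big)=\min_i\,(v(a_i)+it).
\]
The minimum is attained only once. Hence $\cK_t$ is a complete valued skew field, with residue field $k$ and value group $\Gamma=\frac1e\Z+\Z t$. It contains $\D_E$. Its valuation ring $\cO_t$ contains $\D$ when $0<t<1$. We often drop the subscript $t$. The symbol $\det$ denotes the Dieudonn\'e determinant, so $v_t(\det\Theta)$ is defined for invertible matrices $\Theta$ over $\cK_t$.

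\begin{lemma}\label{lem:det}
The ring $\D_E$ is a left and right principal ideal domain. Let $\Theta$ be a square matrix over $\D_E$ that is invertible over its skew field of fractions. Then the left module presented by $\Theta$ is a finite dimensional isocrystal over $\breve E$. If $\lambda$ runs over its slopes, there are $a\in\frac1e\Z$ and $b\in\Z$ such that for all irrational $t<1$,
\[
v_t(\det\Theta)=a+bt-\sum_\lambda(t-\lambda)_+ .
\]
\end{lemma}

\begin{proof}
By Weierstrass division and preparation for skew power series \cite[\S3]{Venjakob}, the ring $\D_E$ is Euclidean on both sides, and each nonzero element is a unit of $\cO_{\breve E}[[V]]$ times a Laurent polynomial with no slopes $\geq1$. Row operations make $\Theta$ triangular, so we may assume that it is one such polynomial $f$. The formula then says that the slopes of $\breve E[F^{\pm1}]/\breve E[F^{\pm1}]f$ are given by the Newton polygon of $f$, which is part of the Dieudonn\'e--Manin classification.
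\end{proof}

\subsection{Lengths and valuations}\label{ss:length}

Let $0\neq\mathfrak j\subset\mathfrak i\subsetneq\cK$ be $\cO$-submodules. We put $\ell(\mathfrak i/\mathfrak j)=\inf v_t(\mathfrak j)-\inf v_t(\mathfrak i)$. A left $\cO$-module has \emph{finite length} if it has a finite filtration with quotients of this form, and its length $\ell$ is the sum of their lengths. By the Schreier refinement theorem, $\ell$ is well defined and additive in exact sequences.

A valuation $w$ on a finite dimensional left $\cK$-vector space is \emph{split} if there is an \emph{orthogonal basis} $(e_j)$, meaning that $w(\sum a_je_j)=\min(v_t(a_j)+w(e_j))$. The restriction of a split valuation to a subspace is split, and two split valuations have a common orthogonal basis. Both facts follow from Gaussian elimination with pivots of least weighted valuation. Over the complete discretely valued field $\breve E$, every valuation is split.

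Fix a reference basis $x_i=\sum a_{ij}e_j$ and put $\vol(w)=v_t(\det(a_{ij}))+\sum w(e_j)$. If $w_1\leq w_0$ are split, then
\begin{equation}\label{eq:vol}
\ell\big(\{w_0\geq0\}/\{w_1\geq0\}\big)=\vol(w_0)-\vol(w_1).
\end{equation}
We write $\gr^\gamma$ for $\{w\geq\gamma\}/\{w>\gamma\}$. Its dimension over $k$ is the number of $j$ with $w(e_j)\equiv\gamma \bmod\Gamma$.

\section{Cartier modules and Newton polygons}

Throughout this section $t\in(0,1)$ is irrational.

\subsection{Admissible valuations}

\begin{definition}
A valuation $w$ on the $\breve E$-vector space $\breve\rho$ is \emph{$t$-admissible} if it is $G$-invariant and
\[
t-1\leq w(\sigma x)-w(x)\leq t\qquad\text{for all }x\neq0 .
\]
\end{definition}

A $G$-stable lattice $\Lambda\subset\rho$ gives a valuation $w_\Lambda$ for which any basis of $\Lambda$ is orthonormal. It is admissible for every $t$.

Put $N=\cK\otimes_E\rho$. This is a left $\cK$-vector space with commuting actions of $G$ and, on the right, of $\D$. Its elements are series $\sum F^ix_i$ with $x_i\in\breve\rho$. We extend $w$ by $w(\sum F^ix_i)=\min(it+w(x_i))$. An orthogonal basis of $\breve\rho$ is then an orthogonal basis of $N$. Since
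\[
(F^ix)F=F^{i+1}\sigma^{-1}(x),\qquad (F^ix)V=F^{i-1}p\,\sigma(x),
\]
admissibility says exactly that $G$, $F$ and $V$ do not decrease $w$.

Let $N_\gamma=\{w\geq\gamma\}$ and $N_{\gamma+}=\{w>\gamma\}$. A \emph{ball of level $\gamma$} is a $G$-stable $(\cO,\D)$-sub-bimodule $N'$ with $N_{\gamma+}\subset N'\subset N_\gamma$. We call a right $\D$-module \emph{nilpotent} if it is a union of finite iterated extensions of $k=\D/(F\D+V\D)$. The operators $F$ and $V$ are topologically nilpotent on $N$, so $N/N'$ is nilpotent.

\begin{lemma}\label{lem:tor}
Let $N'$ be a ball, let $T$ be nilpotent, and let $A$ be a reduced $k$-algebra.
\begin{enumerate}
\item If $V$ is injective on a $\D$-module $M$, then $\Tor_1^\D(N',M)=0$.
\item We have $\Tor_1^\D(T,W(A))=0$ and $k\otimes_\D W(A)=A/A^p$.
\item If $G$ acts on $T$ and on $A$, and $A$ is projective over $k[G]$, then $T\otimes_\D W(A)$ and $N'\otimes_\D W(A)$ are cohomologically trivial.
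\end{enumerate}
\end{lemma}

\begin{proof}
The Koszul resolution of $k$ shows that $\Tor_*^\D(k,M)$ is the homology of
\[
M\xrightarrow{(V,-F)}M\oplus M\xrightarrow{(F,V)}M .
\]
If $V$ is injective on $M$, then $\Tor_2(-,M)$ vanishes on nilpotent modules. The module $N$ is flat because $\D_E$ is a principal ideal domain. Hence $\Tor_1(N',M)=\Tor_2(N/N',M)=0$.

If $Fa+Vb=0$ in $W(A)$, then $a_0^p=0$, so $a=Vc$ and $b=-Fc$. This proves (2).

For (3), first let $T$ be killed by $F$ and $V$. Then $T\otimes_\D W(A)=T\otimes_kA/A^p$. This is projective over $k[G]$, since $A^p$ is a Frobenius twist of $A$. The general $T$ follows from (2) by d\'evissage. Finally $N'\otimes W(A)$ is the kernel of the surjection from the $\Q$-vector space $N\otimes W(A)$ to $(N/N')\otimes W(A)$.
\end{proof}

\subsection{The length formula}

By a \emph{Cartier module} we mean a left $\D$-module that is finitely generated over $W[[V]]$ and on which $V$ is injective.

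\begin{proposition}\label{prop:length}
Let $M$ be a Cartier module with an action of $G$ such that $M/VM$ is projective over $k[G]$. Then $N_0\otimes_\D M$ is cohomologically trivial, and
\[
\ell\big((N_0\otimes_\D M)^G\big)=\ell\big((N_0/N_0F\otimes_kM/VM)^G\big)-\sum_\lambda(t-\lambda)_+ ,
\]
where $\lambda$ runs over the slopes of the isocrystal $(\rho\otimes_{\Z_p}M)^G$. For $w=w_\Lambda$, the first term on the right is $t\dim_k(\overline\Lambda\otimes M/VM)^G$.
\end{proposition}

\begin{proof}
Let $P$ be the projective $W[G]$-module lifting $M/VM$, and lift the identity to an equivariant map $P\to M$. Then $W[[V]]\otimes_WP\to M$ is surjective. By projectivity, $x\mapsto Fx$ lifts to an equivariant $\sigma$-linear map $c:P\to W[[V]]\otimes P$. With $P^\sigma=W\otimes_{\sigma}P$ we obtain
\begin{equation}\label{eq:res}
0\to\D\otimes_WP^\sigma\xrightarrow{\ \phi\ }\D\otimes_WP\to M\to0,\qquad \phi(1\otimes x)=F\otimes x-c(x).
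\end{equation}
This sequence is exact. Indeed, $\phi$ is injective, as one sees from the highest power of $F$. Its cokernel is finitely generated over $W[[V]]$ and maps onto $M$, bijectively modulo $V$. As $V$ is injective on $M$, Nakayama's lemma shows that the cokernel is $M$.

By Lemma \ref{lem:tor}, the sequence stays exact after tensoring with $N_0$. The first two terms become cohomologically trivial. So the third is too, and the sequence of invariants is exact. The same applies to $\phi_0(1\otimes x)=F\otimes x$, for which the third term becomes $N_0/N_0F\otimes_kM/VM$. By \eqref{eq:vol}, the two lengths in the statement differ by $v_t(\det\phi)-v_t(\det\phi_0)$, the determinants being taken on $(N\otimes P^\sigma)^G\to(N\otimes P)^G$.

Choose an $\breve E$-basis of $(\rho\otimes P)^G$, say with $r$ elements, and use its twist for $P^\sigma$. Then $\phi_0$ is the scalar matrix $F$, and $\phi=F-C$ where $C$ has entries in $\cO_{\breve E}[[V]][1/p]$. The matrix $F-C$ presents $(\rho\otimes M)^G$. For $t\ll0$ we have $v_t(\det(F-C))=rt$. Lemma \ref{lem:det} now gives $v_t(\det\phi)=rt-\sum(t-\lambda)_+$ for all $t$. For the last assertion, use a basis of $(\Lambda\otimes P)^G$.
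\end{proof}

\section{Global setup and the Hodge bound}

\subsection{Basic setup}

We will need disconnected covers. From now on a \emph{cover} is a smooth projective curve $Y$ with an action of $G$ that is free on a dense open set, together with a finite set $B\subset X=Y/G$ that contains the branch points and meets every component. We put $g-1=-\chi(X,\cO_X)$. The multiplicity of one cover relative to another is defined using the local monodromies at all points of $B$.

Let $\tilde B=\pi^{-1}(B)$ and $\cA=\cO(Y-\tilde B)$. Let $K=\prod_{Q\in B}K_Q$, and let $\fm=\prod\fm_Q$ be the product of the maximal ideals. Choose open $k[G]$-submodules $\fa_Q\subset\fm_Q$ that are projective and closed under multiplication, and put $\fa=\prod\fa_Q$. For instance, take $\fa_Q=x^j\widehat\cO_{X,Q}[G]\vartheta$, where $\vartheta$ generates a normal basis, $x$ is a uniformizer at $Q$ and $j\gg0$. Define
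\[
M=\frac{W(K)}{W(\cA)+W(\fm)},\qquad \tilde M=\frac{W(K)}{W(\cA)+W(\fa)},\qquad U_Q=\frac{W(\fm_Q)}{W(\fa_Q)} .
\]
Since $\cA\cap\fm=0$, these are Cartier modules, and
\begin{equation}\label{eq:UM}
0\to\bigoplus_{Q\in B}U_Q\to\tilde M\to M\to0
\end{equation}
is exact. Each $U_Q$ is killed by a power of $F$, and hence of $p$. The modules $\cA$ and $K$ are projective over $k[G]$, because they are rings of functions on $G$-torsors. So
\[
\cH=\tilde M/V\tilde M=K/(\cA\oplus\fa)
\]
is projective as well. There is also an exact sequence
\begin{equation}\label{eq:MW}
0\to W^{\pi_0(Y)}\to W^{\tilde B}\to M\to H^1(Y,W\cO_Y)\to0 .
\end{equation}

Let $\bn_Y(t)=\sum(t-\lambda)_+$, summed over the slopes of $(\rho\otimes M)^G$. We normalize Frobenius elements so that $NP(Y,\rho)$ is the Newton polygon of $(\rho\otimes H^1_{cris}(Y))^G$. The module $H^1(Y,W\cO_Y)$ is finite free over $W$, and up to isogeny it is the part of $H^1_{cris}(Y)$ of slope $<1$ \cite[II.2--II.3]{Illusie}. So for connected $Y$,
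\begin{equation}\label{eq:z}
\bn_Y(t)=NP(Y,\rho)^*(t)+zt,\qquad z=\sum_{Q\in B}\dim\rho^{I_Q}-\dim\rho^G .
\end{equation}

\subsection{The gap between Newton and Hodge}

For a $t$-admissible $w$ define
\begin{equation}\label{eq:h}
\bh_Y(t,w)=\ell\big((N_0/N_0F\otimes_k\cH)^G\big)-\sum_{Q\in B}\ell\big((N_0\otimes_\D U_Q)^G\big).
\end{equation}
For a ball $N'$ let
\[
\Delta(N')=\Tr(N'\otimes_\D M),\qquad\text{and put}\qquad \delta_Y(t,w)=\ell(\Delta(N_0)).
\]
Right multiplication by $1-F$ is bijective on $N'$, so $N'\otimes_\D W=0$. By \eqref{eq:MW}, we have $N'\otimes M=N'\otimes H^1(Y,W\cO_Y)$. In particular $\Delta(N')$ does not depend on $B$.

\begin{theorem}\label{thm:gap}
We have $\bh_Y(t,w)=\bn_Y(t)+\delta_Y(t,w)$. In particular, $\bh_Y(t,w)\geq\bn_Y(t)$, and $\bh_Y$ does not depend on $\fa$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:tor}, the sequence \eqref{eq:UM} stays exact after tensoring with $N_0$. Every invariant of $N_0\otimes\tilde M$ is a trace, by Proposition \ref{prop:length}. Hence
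\[
0\to\bigoplus_Q(N_0\otimes U_Q)^G\to(N_0\otimes\tilde M)^G\to\Delta(N_0)\to0
\]
is exact. Now apply Proposition \ref{prop:length} to $\tilde M$, and note that $\tilde M[1/p]=M[1/p]$.
\end{proof}

\begin{lemma}\label{lem:locality}
If $Y'$ has multiplicity $m$ relative to $Y$, then
\[
\bh_{Y'}(t,w)-n(g'-1)t=m\big(\bh_Y(t,w)-n(g-1)t\big).
\]
\end{lemma}

\begin{proof}
Use the same $\fa_Q$ for both covers. The sum in \eqref{eq:h} is then multiplied by $m$. The first term is additive in the projective module $\cH$, and it equals $\ell(N_0/N_0F)=nt$ for the module $k[G]$. Projective modules are determined by their Brauer characters. So it suffices to show that the Brauer character of $[\cH]-(g-1)[k[G]]$ is a sum of terms each depending only on a pair $(K_Q,\fa_Q)$.

The class of $\cH$ is that of $\widehat\cO_{Y,\tilde B}/\fa$ minus the equivariant Euler characteristic of $\cO_Y$. At the identity, the claim is the Riemann--Hurwitz formula. At any other element of order prime to $p$, the Lefschetz fixed point formula expresses the Brauer trace on the Euler characteristic through the cotangent spaces at the fixed points \cite[\S3]{Kock}. These points lie in $\tilde B$.
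\end{proof}

\subsection{Local slope sets}\label{ss:local}

In this subsection $w=w_\Lambda$, so that $N_0=\cO_t\otimes_{\cO_E}\Lambda$.

\begin{proposition}\label{prop:local}
There are an integer $c_Q$ and a finite multiset $S_Q(\Lambda)\subset(0,1)\cap\Q$ such that for all irrational $t\in(0,1)$,
\[
\ell\big((N_0\otimes U_Q)^G\big)=c_Qt-\sum_{\lambda\in S_Q(\Lambda)}(t-\lambda)_+ .
\]
The multiset depends only on the actions of an inertia group $I$ on $K_y$ and $\Lambda$. It is additive in direct sums. If $\Lambda|_I$ is induced from a lattice $\Lambda'$ for a subgroup $I'$, then it is the multiset attached to the actions of $I'$ on $K_y$ and $\Lambda'$. It is empty if $\Lambda|_I$ is projective, and in particular if $Q$ is tame.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:length} for the trivial group, $N_0\otimes U_Q$ has length $nt\dim(\fm_Q/\fa_Q)$. The invariants form the kernel of
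\[
(\tau-1)_{\tau\in G}:N_0\otimes U_Q\to(N_0\otimes U_Q)^{\oplus|G|}.
\]
So their length differs from the length of the cokernel by an integer multiple of $t$. The cokernel is the base change to $\cO_t$ of a finitely presented $\cO_E\otimes\D$-module that does not depend on $t$. Its length is the minimum of $v_t(\det\Theta)$ over the maximal square submatrices $\Theta$ of a presentation matrix. By Lemma \ref{lem:det}, this is concave and piecewise linear, with integer slopes and finitely many rational break points. The length of the invariants tends to $0$ with $t$, and the formula follows.

Any two choices of $\fa_Q$ contain a third. If $\fa'_Q\subset\fa_Q$, then Proposition \ref{prop:length} applies to $W(\fa_Q)/W(\fa'_Q)$ and shows that only $c_Q$ changes. We may therefore take $\fa_Q$ to be induced from some $\fa_y\subset K_y$. The assertions on $I$ and $I'$ then follow from Frobenius reciprocity, and additivity is clear. For $I'=1$ we may take $\fa_y$ to be the maximal ideal. So the multiset is empty for free lattices, and hence for their summands.
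\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
By Propositions \ref{prop:length} and \ref{prop:local}, there is an integer $a_0$ with
\[
\bh_Y(t,w_\Lambda)-zt=a_0t+\sum_Q\sum_{\lambda\in S_Q(\Lambda)}(t-\lambda)_+ .
\]
By Theorem \ref{thm:gap} and \eqref{eq:z}, this equals $NP(\rho)^*(t)+\delta_Y(t,w_\Lambda)$. Proposition \ref{prop:length} for the trivial group gives
\[
0\leq\delta_Y(t,w_\Lambda)\leq\ell(N_0\otimes M)=n\Big(t\dim M/VM-\sum_\lambda(t-\lambda)_+\Big),
\]
where $\lambda$ now runs over the slopes of $M$. As $M$ is finite free over $W$, we have $\dim M/VM=\sum(1-\lambda)$. So the right side tends to $0$ as $t\to0$ and as $t\to1$. Lemma \ref{lem:legendre} finishes the proof.
\end{proof}

\begin{remark}\label{rem:a0}
Suppose $F^r$ kills $U_Q$. For small $t$, the module $N_0/N_0F^r$ is killed by $V$ and by the maximal ideal of $\cO_E$. So $N_0\otimes U_Q$ is the base change of $\overline\Lambda\otimes\fm_Q/\fa_Q$ along the flat map $k[F]/F^r\to\cO_t/\cO_tF^r$. This gives $c_Q=\dim(\overline\Lambda\otimes\fm_Q/\fa_Q)^G$, and hence
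\[
a_0=\dim H^1\big(X,(\overline\Lambda\otimes\pi_*\cO_Y(-\tilde B))^G\big)-z .
\]
\end{remark}

\section{Residual modules}

We now study when $\delta_Y(t,w)$ vanishes.

\subsection{Cohomology and semistability}

A \emph{residual module} is a quotient $T=N'/N''$, where $N''\subset N'$ are balls of the same level for some pair $(t,w)$. The two balls are part of the data. A submodule of $T$ means the image of an intermediate ball, so submodules and quotients are again residual modules. We have
\[
\gr^\gamma N=\bigoplus_jF^j\gr^{\gamma-jt}\breve\rho .
\]
On the $j$-th summand, right multiplication by $c\in k$ agrees with left multiplication by $c^{p^j}$. These characters of $k^\times$ are distinct, so every residual module has a grading $T=\bigoplus T^{(j)}$. The operators $F$ and $V$ have degrees $1$ and $-1$, and $FV=VF=0$.

\begin{definition}
Let $H^0(Y,T)$ and $H^1(Y,T)$ be the kernel and the cokernel of $\Delta(N'')\to\Delta(N')$. We write $h^i(Y,T)$ for their dimensions over $k$ and $\chi(Y,T)=h^0(Y,T)-h^1(Y,T)$.
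\end{definition}

For $T'\subset T$, the kernel--cokernel sequence is
\begin{equation}\label{eq:six}
0\to H^0(T')\to H^0(T)\to H^0(T/T')\to H^1(T')\to H^1(T)\to H^1(T/T')\to0 .
\end{equation}

These groups have a finite dimensional description. Choose an exact sequence $0\to P_1\to P_0\to M\to0$ with $P_0$ finite free over $\D[G]$. By \eqref{eq:res} for the trivial group and Schanuel's lemma, $P_1$ is finite projective over $\D$. Write $P_i$ as a summand of $\D^{s_i}$. Then
\[
C_i=(N\otimes_\D P_i)^G\subset N^{s_i}
\]
carries the split valuation induced by $w$, and $(N'\otimes P_i)^G=C_i\cap N'^{\,s_i}$. The map $C_1\to C_0$ is bijective because $N\otimes M=0$. Since $N'\otimes P_0$ is cohomologically trivial, we have an exact sequence
\[
0\to C_1\cap N'^{\,s_1}\to C_0\cap N'^{\,s_0}\to\Delta(N')\to0 .
\]
Therefore
\begin{equation}\label{eq:deltavol}
\delta_Y(t,w)=\vol(w|_{C_0})-\vol(w|_{C_1}).
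\end{equation}
Moreover, for a submodule $T\subset\gr^\gamma N$, the groups $H^i(Y,T)$ are the kernel and cokernel of
\begin{equation}\label{eq:fin}
\gr^\gamma C_1\cap T^{s_1}\to\gr^\gamma C_0\cap T^{s_0}.
\end{equation}
By \eqref{eq:six}, all the $h^i(Y,T)$ are finite and $\chi$ is additive.

\begin{lemma}\label{lem:var}
\begin{enumerate}
\item If $H^0(Y,\gr^\gamma N)=0$ for all $\gamma$, then $\delta_Y(t,w)=0$.
\item Let $T\subset\gr^\gamma N$ be a submodule. There are valuations $w_\eta$, independent of $Y$, with $\sup|w_\eta-w|\leq\eta$, such that for small $\eta>0$ the valuation $w_\eta$ is $t$-admissible and
\[
\delta_Y(t,w_\eta)=\delta_Y(t,w)-\eta\,\chi(Y,T).
\]
\item If $Y'$ has multiplicity $m$, then $\chi(Y',T)=m\chi(Y,T)$ for every residual module $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a common orthogonal basis of $C_1\cong C_0$. If the two valuations differ on a basis vector, that vector gives a nonzero element in the kernel of some $\gr^\gamma C_1\to\gr^\gamma C_0$.

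(2) Since $T$ is graded, there is an orthogonal basis $(x_i)$ of $\breve\rho$ and integers $j_i$ such that $F^{j_1}x_1,\dots,F^{j_r}x_r$ reduce to a basis of $T$. Define $w_\eta$ by keeping $(x_i)$ orthogonal and raising $w(x_1),\dots,w(x_r)$ by $\eta$. If $x\in N_\gamma$ reduces into $T$, then $w_\eta(x)\geq\gamma+\eta$ for small $\eta$. The operators $F$, $V$ and the elements of $G$ are $\cK$-linear and preserve $T$. So $w_\eta$ is admissible for small $\eta$.

Now choose an orthogonal basis of $C_i$, part of which reduces to a basis of $\gr^\gamma C_i\cap T^{s_i}$. For small $\eta$, the valuations of these vectors rise by $\eta$ and their leading terms do not change. The valuations of the other vectors do not change, and their leading terms are projected modulo $T^{s_i}$. The new leading terms are independent, so the basis remains orthogonal. Thus $\vol(w|_{C_i})$ rises by $\eta\dim(\gr^\gamma C_i\cap T^{s_i})$. Apply \eqref{eq:deltavol} and \eqref{eq:fin}.

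(3) By additivity we may assume $T\subset\gr^\gamma N$. By (2) and Theorem \ref{thm:gap}, we have $\eta\chi(Y,T)=\bh_Y(t,w)-\bh_Y(t,w_\eta)$. Now use Lemma \ref{lem:locality}.
\end{proof}

We fix the original cover $Y$ and put
\[
\chi(T)=\chi(Y,T),\qquad\kappa(T)=\max_{T'\subset T}\chi(T')\geq0 .
\]

\begin{remark}\label{rem:field}
We will replace $k$ by larger algebraically closed fields. A valuation $w$ is extended by keeping an orthogonal basis orthogonal. The modules $M$ and $P_i$ and the valued spaces $C_i$ commute with such an extension. So $\delta_Y$, $\bh_Y$ and the $h^i(Y,T)$ do not change. Neither does $\kappa(T)$, since by \eqref{eq:fin} the function $\chi$ is constructible on the variety of submodules of $T$.
\end{remark}

\begin{proposition}\label{prop:ss}
For every irrational $t\in(0,1)$ there is a $t$-admissible $w$ such that $\kappa(\gr^\gamma N)=0$ for all $\gamma$. We call such a $w$ \emph{semistable}. It satisfies $\bh_Y(t,w)\in\Gamma$.
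\end{proposition}

\begin{proof}
The $t$-admissible valuations form a nonempty complete metric space for the distance $\sup|w-w'|$. The function $\delta_Y(t,\cdot)$ is nonnegative, and it is Lipschitz by \eqref{eq:deltavol}. By Ekeland's variational principle \cite{Ekeland}, there is a $w$ with
\[
\delta_Y(t,w')\geq\delta_Y(t,w)-\tfrac12\sup|w-w'|\qquad\text{for all admissible }w' .
\]
Lemma \ref{lem:var} gives $\chi(T)\leq\frac12$, and so $\chi(T)\leq0$, for every $T\subset\gr^\gamma N$.

For a semistable $w$, the numbers $\chi(\gr^\gamma N)=\dim\gr^\gamma C_1-\dim\gr^\gamma C_0$ are $\leq0$, and their sum over $\gamma\in\mathbb R/\Gamma$ is zero. So they all vanish. By \eqref{eq:deltavol} this implies $\delta_Y(t,w)\in\Gamma$. Also $\bn_Y(t)\in\Gamma$, because the slopes of an isocrystal over $\breve E$ add up to an element of $\frac1e\Z$.
\end{proof}

\subsection{Description by differentials}\label{ss:diff}

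For a residual module $T=N'/N''$ and a $k$-algebra $A$, write $\Phi(A)=T\otimes_\D W(A)$. Put
\[
\cL=W(K)/W(\fm),\qquad\cL(T)=\Tr(N'\otimes\cL)/\Tr(N''\otimes\cL).
\]
This makes sense: as a $\D$-module, $\cL$ is a sum of copies of $W(k[u^{-1}])$, so $N''\otimes\cL\to N'\otimes\cL$ is injective by Lemma \ref{lem:tor}. The same lemma, applied to $0\to W(\cA)\to\cL\to M\to0$, gives
\[
0\to(N'\otimes W(\cA))^G\to\Tr(N'\otimes\cL)\to\Delta(N')\to0 .
\]
By the snake lemma we get an exact sequence
\begin{equation}\label{eq:geom}
0\to H^0(Y,T)\to\Phi(\cA)^G\xrightarrow{\ \loc\ }\cL(T)\to H^1(Y,T)\to0 .
\end{equation}
Here $\loc$ is the restriction of the composite
\begin{equation}\label{eq:loc}
\Phi(K)^G\xrightarrow{\ \Tr^{-1}\ }\Phi(K)_G\to\big(\Phi(K)/\Phi(\fm)\big)_G\xrightarrow{\ \Tr\ }\cL(T).
\end{equation}

Left multiplication by a power of $F$ shifts the grading of $T$ and does not change the $h^i$. We use it to \emph{normalize} each nonzero $T$ so that its lowest degree is $0$. We then define two $k$-linear maps.

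The first uses Serre's additive maps
\[
D_j:W(\cA)\to\Omega^1_\cA,\qquad D_j(a_0,a_1,\dots)=\sum_{i=0}^ja_i^{p^{j-i}-1}da_i .
\]
They satisfy $D_jF=0$, $D_jV=D_{j-1}$ (with $D_{-1}=0$) and $D_j([c]a)=c^{p^j}D_j(a)$ for $c\in k$. Moreover $D_j$ is injective on $W_{j+1}(\cA)/FW_{j+1}(\cA)$ \cite[\S7]{Serre}. So there is a well defined map
\[
\omega:\Phi(\cA)\to T^{(0)}\otimes_k\Omega^1_\cA,\qquad\omega(x\otimes a)=xV^j\otimes D_j(a)\quad\text{for }x\in T^{(j)}.
\]
The second comes from $T^{(0)}V=0$. It is the composite
\[
\theta:T^{(0)}\otimes_kH^1(Y,\cO_Y)\to T\otimes_\D H^1(Y,W\cO_Y)\xrightarrow{\ \Tr\ }H^1(Y,T),
\]
in which the last arrow is surjective.

Let $J\subset T^{(0)}$ be a $G$-stable subspace. The smallest and the largest submodules with degree zero part $J$ are
\[
T_J=J\D,\qquad T^J=\bigoplus_j\{x\in T^{(j)}\mid xV^j\in J\}.
\]

\begin{lemma}\label{lem:J}
We have $H^0(Y,T^J)=\{s\in H^0(Y,T)\mid\omega(s)\in J\otimes\Omega^1_\cA\}$. The subspace $\theta(J\otimes H^1(Y,\cO_Y))$ has codimension $h^1(Y,T/T_J)$ in $H^1(Y,T)$.
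\end{lemma}

\begin{proof}
On $T/T^J$, the map $V^j$ from degree $j$ to degree $0$ is injective, and hence $F=0$. So, forgetting $G$, this module is a direct sum of modules $\D/(F\D+V^{j+1}\D)$. On such a summand $\omega$ is the injective map $D_j$. The first claim now follows from \eqref{eq:six}. Since $J$ generates $T_J$, the subspace in the second claim is the image of $H^1(Y,T_J)$, and we use \eqref{eq:six} again.
\end{proof}

Let $x,y\in Y-\tilde B$ be points with local parameters $u_x,u_y$. Let $\omega_x(s)\in T^{(0)}$ be the value of $\omega(s)/du_x$ at $x$. Let $\xi_y\in H^1(Y,\cO_Y)$ be the class of the principal part $1/u_y$. Define
\[
\beta_{x,y}:H^0(Y,T)\to H^1(Y,T),\qquad\beta_{x,y}(s)=\theta(\omega_x(s)\otimes\xi_y).
\]
By Serre duality the $\xi_y$ span $H^1(Y,\cO_Y)$, and the matrix entries of $\beta_{x,y}$ are the values of sections of $\Omega^1\boxtimes\Omega^1$ on $(Y-\tilde B)^2$.

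\section{Deforming the cover}

\subsection{Two types of deformations}

Let $Y$ be any cover and let $Z\subset X-B$ be a finite set. Start with the trivial formal deformation of $Y-\pi^{-1}(Z)$ over $k[[\epsilon]]$. We fill in the missing points in one of two ways, by formal patching modulo each power of $\epsilon$ (see \cite{HS}).
\begin{enumerate}
\item[I.] (Handles.) The set $Z$ consists of the images of points $x_1,y_1,\dots,x_r,y_r$, and these images are distinct. For $c_i\in k^\times$, we glue in the rings $k[[\epsilon,u_{x_i},u_{y_i}]]/(u_{x_i}u_{y_i}-c_i\epsilon)$ and their translates under $G$. Put
\[
\beta=\sum_ic_i(\beta_{x_i,y_i}+\beta_{y_i,x_i}).
\]
\item[II.] (Schiffer variation.) The set $Z$ is the image of one point $x$. We glue in $k[[\epsilon,u']]$, where $u'=u_x+\epsilon/u_x$, and its translates. Put $\beta=\beta_{x,x}$.
\end{enumerate}
The divisor $\tilde B$ is ample on the special fiber. So the formal scheme is the completion of a flat projective curve $\mathcal Y$ over $k[[\epsilon]]$ with an action of $G$. Its fiber $Y'$ over $k'=\overline{k((\epsilon))}$ is smooth, and is a cover with the same local monodromy as $Y$. It is connected if the special fiber is. We have $g'=g+r$ in type I and $g'=g$ in type II.

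\begin{proposition}\label{prop:deform}
For every normalized residual module $T$ we have $h^0(Y',T)\leq\dim\ker\beta$. In particular, $h^0(Y',T)\leq h^0(Y,T)$.
\end{proposition}

\begin{proof}
We break the proof into three steps.

\emph{Step 1: the functor $\Phi$ over a base.}
Let $R$ be the valuation ring of $k'$, with maximal ideal $\fm_R$. It is perfect and has residue field $k$. Make $R\otimes_kT$ a right $W(R)[F,V]$-module by letting $a\in W(R)$ act in degree $j$ as $a_0^{p^j}$. For an $R$-algebra $A$, define the $R$-module
\[
\Phi(A)=(R\otimes_kT)\otimes_{W(R)[F,V]}W(A).
\]
Filter $T$ so that each quotient lies in a single degree. If $A$ is reduced, the proof of Lemma \ref{lem:tor} shows that $\Phi(A)$ is an iterated extension of Frobenius twists of $A/A^p$, and that part (3) of that lemma still holds. We use this d\'evissage several times.

Let $K_R=\prod_{y\in\tilde B}R((u_y))$. Then $\Phi(K_R)$ is torsion-free and cohomologically trivial. Its quotient by $\prod\Phi(u_yR[[u_y]])$ is $R\otimes_k(\Phi(K)/\Phi(\fm))$. So \eqref{eq:loc} defines a map
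\[
\loc:\Phi(K_R)^G\to R\otimes_k\cL(T),
\]
compatible with the maps $\loc$ over $k$ and over $k'$.

\emph{Step 2: specialization.}
Let $\cA_R$ be the coordinate ring of $\mathcal Y_R-\tilde B$. For $j\gg0$, the module $A_j=H^0(\mathcal Y_R,\cO(j\tilde B))$ is finite free and commutes with base change. The special fiber is reduced. So the modules $A_{pj}/A_j^p$ are finite free, and the transition maps between them are injective modulo $\fm_R$. Hence their union $\cA_R/\cA_R^p$ is free over $R$. By d\'evissage, $\Phi(\cA_R)$ is free and its formation commutes with passage to either fiber. Normalizing a node does not change $A/A^p$, so the special fiber of $\Phi(\cA_R)$ is $\Phi(\cA)$.

By \eqref{eq:geom}, $H^0(Y',T)$ is a finite dimensional subspace of $k'\otimes\Phi(\cA_R)$. Its intersection with $\Phi(\cA_R)$ is a free direct summand of rank $h^0(Y',T)$. If $s$ lies in this intersection, then $s$ is invariant and $\loc(s)=0$. So its reduction $\bar s$ lies in $H^0(Y,T)$. It remains to show that $\beta(\bar s)=0$.

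\emph{Step 3: the first order term.}
Put $\bar R=R/\epsilon\fm_R$ and $\bar\Phi(A)=\bar R\otimes_R\Phi(A)$. All degrees of $T$ are nonnegative, so $x\otimes V^i[\epsilon^2a]\in\epsilon^2\Phi(A)$. Thus $\bar\Phi(A)$ depends only on $A/\epsilon^2A$. Also, if $x^{(0)}$ is the degree zero part of $x\in R\otimes T$, then
\begin{equation}\label{eq:first}
x\otimes[\epsilon a]=\epsilon\,x^{(0)}\otimes[a]\qquad\text{in }\bar\Phi(A).
\end{equation}
Let $\cA^\circ$ be the coordinate ring of $Y-\pi^{-1}(B\cup Z)$. The deformation is trivial away from $Z$, so $s$ gives an element $s^\circ\in\bar R\otimes_k\Phi(\cA^\circ)^G$. We compute $\loc(s^\circ)$ in the sequence \eqref{eq:geom} for the set $B\cup Z$.

The component at $B$ is zero. Indeed, $s$ and $s^\circ$ have the same image in $\bar\Phi(K_R)$. The map $\bar R\otimes\Phi(K_R)^G\to\bar\Phi(K_R)$ is injective, since $\Phi(K_R)$ is torsion-free. The group $G$ acts freely above $Z$, so the component at $Z$ is the collection of principal parts of $s^\circ$ in the groups $\bar\Phi(R((u)))/\bar\Phi(R[[u]])$.

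In type I, consider a node $u_xu_y=c\epsilon$. Every Witt vector is a $V$-adic sum of terms $V^i[a]$, where $a$ can be taken from any set that additively generates the ring. Constants contribute nothing, as $\Phi(R)=0$. So at the node, modulo $\epsilon^2$, we can write
\[
s=x_1\otimes[u_x]+x_2\otimes[u_y]+\sum x'\otimes[a],\qquad a\in u_x^2R[[u_x]]\cup u_y^2R[[u_y]].
\]
By the definition of $\omega$, the reduction of $x_1^{(0)}$ is $\omega_x(\bar s)$. Substitute $u_x=c\epsilon/u_y$. The terms with $a\in u_x^2R[[u_x]]$ vanish. By \eqref{eq:first}, the principal part at $y$ is $c\epsilon\,\omega_x(\bar s)\otimes[1/u_y]$. The same holds with $x$ and $y$ exchanged.

In type II, write $s=x_1\otimes[u']+\sum x'\otimes[a]$ with $a\in u'^2R[[u']]$. Modulo $\epsilon^2$, each such $a$ lies in $R[[u_x]]$. The Witt vector $[u']-[u_x]-[\epsilon/u_x]$ has zeroth coordinate $0$. For $i\geq1$, its $i$-th coordinate is congruent to an integer multiple of $\epsilon u_x^{p^i-2}$, which is regular. So the principal part at $x$ is $\epsilon\,\omega_x(\bar s)\otimes[1/u_x]$.

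In both cases, the image of $\loc(s^\circ)$ in $\bar R\otimes_kH^1(Y,T)$ is $\epsilon\otimes\beta(\bar s)$. This image is zero by \eqref{eq:geom}. Since $\epsilon\neq0$ in $\bar R$, we conclude that $\beta(\bar s)=0$.
\end{proof}

\subsection{Generic covers}

We now consider all covers $Y'$, over algebraically closed extensions of $k$, that have some multiplicity $m\geq1$ relative to the original cover. By \eqref{eq:six} and Lemma \ref{lem:var} we have $h^0(Y',T)\geq m\kappa(T)$. We say that $Y'$ is \emph{generic for $T$} if equality holds. This property is preserved by disjoint unions and, by Proposition \ref{prop:deform}, by both types of deformation.

If $Y'$ is generic for $T^J$, then
\begin{equation}\label{eq:good0}
h^0(Y',T^J)\leq m\kappa(T).
\end{equation}
We also have $\kappa(T/T_J)\leq\kappa(T)-\chi(T_J)$. So if $Y'$ is generic for $T/T_J$, then
\begin{equation}\label{eq:good1}
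h^1(Y',T/T_J)\leq m(\kappa(T)-\chi(T)).
\end{equation}

We need the following theorem on non-commutative rank. It is usually stated for square matrices, and the general case follows by adding zero rows or columns.

\begin{theorem}[{\cite{FR}, \cite[\S1]{IQS}}]\label{thm:nc}
Let $H^0,H^1$ be finite dimensional vector spaces over an infinite field $k$ and let $\cB\subset\Hom(H^0,H^1)$ be a subspace. Assume that $\dim\Sigma-\dim\cB\Sigma\leq c$ for every subspace $\Sigma\subset H^0$. Then for some $r\geq1$, the space $\mathrm{Mat}_r(k)\otimes\cB$ contains a map whose kernel has dimension at most $rc$.
\end{theorem}

\begin{proposition}\label{prop:generic}
For every finite set $\mathcal T$ of residual modules, there is a cover that is generic for all of them.
\end{proposition}

\begin{proof}
We prove this over all algebraically closed extensions of $k$ at once, using Remark \ref{rem:field}. Replacing one member of a finite set by finitely many modules of smaller dimension is a well-founded relation, and we argue by induction on it. There is nothing to prove if all members are zero. Otherwise pick $T\neq0$ in $\mathcal T$, normalize it, and write $\kappa=\kappa(T)$.

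\emph{Step 1: a disconnected cover.}
Let $\mathrm{Gr}$ be the projective variety of $G$-stable subspaces $J\subset T^{(0)}$, and let $d$ be its dimension. Call $J$ \emph{bad} for $Y'$ if $J\neq T^{(0)}$ and \eqref{eq:good0} fails, or if $J\neq0$ and \eqref{eq:good1} fails. The points $0$ and $T^{(0)}$ are isolated in $\mathrm{Gr}$, so the bad locus is closed by Lemma \ref{lem:J}. The modules $T^J$ for $J\neq T^{(0)}$, and $T/T_J$ for $J\neq0$, are smaller than $T$. So by induction, for any finite subset of $\mathrm{Gr}$, there is a cover that is generic for $\mathcal T-\{T\}$ and whose bad locus misses that subset.

Choose such covers $Y_1,\dots,Y_{2d+1}$ successively. For $Y_i$, let the finite subset contain a point of each irreducible component of $\mathrm{Gr}$ and of each irreducible component of each intersection of earlier bad loci. An intersection of $j$ bad loci then has dimension at most $d-j$. So each $J$ is bad for at most $d$ of the covers, and $0$ and $T^{(0)}$ are never bad.

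Let $m_i$ be the multiplicity of $Y_i$, and consider the excess
\[
\varepsilon_i=h^0(Y_i,T)-m_i\kappa=h^1(Y_i,T)-m_i(\kappa-\chi(T)).
\]
If some $\varepsilon_i$ is zero we are done. Otherwise, replace each $Y_i$ by a disjoint union of copies of itself so that all the $\varepsilon_i$ have a common value $\varepsilon$. For a cover $Y'$ put
\[
f(Y',J)=h^0(Y',T^J)+h^1(Y',T/T_J)-h^1(Y',T).
\]
We always have $f(Y_i,J)\leq h^0(Y_i,T)=m_i\kappa+\varepsilon$. If $J$ is $0$ or $T^{(0)}$, then $f(Y_i,J)\leq m_i\kappa$. For any other $J$ that is not bad for $Y_i$, we have $f(Y_i,J)\leq m_i\kappa-\varepsilon$. Let $Y_*=\bigsqcup Y_i$, which has multiplicity $m_*=\sum m_i$. Adding these inequalities gives
\[
f(Y_*,J)\leq m_*\kappa\qquad\text{for all }J\in\mathrm{Gr}.
\]

\emph{Step 2: the space of matrices.}
Let $\cB$ be the span of the maps $\beta_{x,y}$ for $Y_*$. Given $\Sigma\subset H^0(Y_*,T)$, let $J$ be the span of the $\omega_x(s)$ with $s\in\Sigma$. It is $G$-stable because $\omega(s)$ is invariant. By Lemma \ref{lem:J} we have $\Sigma\subset H^0(Y_*,T^J)$, and $\cB\Sigma=\theta(J\otimes H^1(Y_*,\cO_{Y_*}))$ has codimension $h^1(Y_*,T/T_J)$. Hence
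\[
\dim\Sigma-\dim\cB\Sigma\leq f(Y_*,J)\leq m_*\kappa .
\]
By Theorem \ref{thm:nc}, for some $r$ the elements of a dense open subset of $\mathrm{Mat}_r(k)\otimes\cB$ have kernel of dimension at most $rm_*\kappa$.

\emph{Step 3: attaching handles.}
Take $r$ ``left'' copies and $r$ ``right'' copies of $Y_*$. Between each left copy and each right copy attach handles $(x,y)$, so many that the $\beta_{x,y}$ span $\cB$ and the $\beta_{y,x}$ also span $\cB$. Any dense set of pairs spans $\cB$, so the points can be chosen in distinct orbits. The map $\beta$ consists of a block from left to right and a block from right to left. Each block is a surjective linear function of $(c_i)$ with values in $\mathrm{Mat}_r(k)\otimes\cB$. So for general $(c_i)$ we have $\dim\ker\beta\leq2rm_*\kappa$. By Proposition \ref{prop:deform}, the deformed cover, which has multiplicity $2rm_*$, is generic for $T$. It is still generic for $\mathcal T-\{T\}$.
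\end{proof}

\section{Finishing the proofs}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:finish}

Let $Y$ be the connected cover of \S\ref{ss:main}. For irrational $t\in(0,1)$ put
\[
\bh(t)=\inf_w\bh_Y(t,w),
\]
where $w$ runs over the $t$-admissible valuations. We will show that there is a polygon $HP(Y,\rho)$, with the same endpoints as $NP(Y,\rho)$, such that
\begin{equation}\label{eq:HP}
HP(Y,\rho)^*(t)=\bh(t)-zt .
\end{equation}

For a cover $Y'$ of multiplicity $m$, define the convex function
\[
\tilde\bn_{Y'}(t)=\tfrac1m\big(\bn_{Y'}(t)-n(g'-1)t\big)+n(g-1)t .
\]
By Theorem \ref{thm:gap} and Lemma \ref{lem:locality},
\[
\bh_Y(t,w)=\tilde\bn_{Y'}(t)+\tfrac1m\delta_{Y'}(t,w).
\]
In particular $\tilde\bn_{Y'}\leq\bh$. Now let $w$ be semistable for $t$. Only finitely many classes $\gamma$ modulo $\Gamma$ have $\gr^\gamma N\neq0$. By Proposition \ref{prop:generic}, some $Y'$ is generic for all of these modules, which means that $H^0(Y',\gr^\gamma N)=0$. Then $\delta_{Y'}(t,w)=0$ by Lemma \ref{lem:var}. With Proposition \ref{prop:ss} this gives
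\begin{equation}\label{eq:touch}
\tilde\bn_{Y'}(t)=\bh(t)=\bh_Y(t,w)\in\tfrac1e\Z+\Z t .
\end{equation}

\paragraph{The function $\bh$ is piecewise linear.}
Near $t$, the function $\tilde\bn_{Y'}$ is a line with rational coefficients. This line lies below $\bh$ and touches it at $t$. Since $t$ is irrational, \eqref{eq:touch} shows that its constant term lies in $\frac1e\Z$ and its slope lies in $\Z$. The function $\bh$ lies between the piecewise linear functions $\bn_Y$ and $\bh_Y(\cdot,w_\Lambda)$, which agree at $0$ and at $1$. So the slopes and constant terms of these lines are bounded, and only finitely many lines occur. Thus $\bh$ is the maximum of finitely many lines with integer slopes.

Lemma \ref{lem:legendre} now gives the polygon \eqref{eq:HP} and the inequalities in (1). Its dependence on $g$ and the local monodromy alone, and part (2), follow from Lemma \ref{lem:locality}. If $\overline\Lambda$ is absolutely irreducible, then $\cO_E[G]\to\mathrm{End}(\Lambda)$ is surjective. So every $G$-invariant valuation is $w_\Lambda$ plus a constant. Constants do not affect \eqref{eq:deltavol}, and hence $HP(\rho)=HP(\Lambda)$.

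\paragraph{The bound is attained.}
Choose an irrational $t_j$ in the interior of each interval on which $\bh$ is linear, and a semistable $w_j$ for $t_j$. Let $\mathcal T$ be the finite set of the corresponding modules $\gr^\gamma N$. By Proposition \ref{prop:generic}, some $Y'$ is generic for $\mathcal T$. The convex function $\tilde\bn_{Y'}$ lies below $\bh$ and meets it at each $t_j$. It therefore lies above each linear piece of $\bh$, and so it equals $\bh$.

Attaching further handles preserves genericity and the multiplicity. In this way we make $Y'$ connected, and then raise $g'$ one step at a time. For these covers $NP(Y',\rho)=HP(Y',\rho)$.

\paragraph{Descent to $\overline\F_p$.}
The cover $Y'$ is defined over an extension of $\overline\F_p$. At each ramified point it has a parameter $u$ in which the inertia group acts by the same power series as on $Y$. By Krasner's lemma, a faithful action of a finite group on $k[[u]]$ is determined up to conjugacy by its reduction modulo a large power of $u$. Spread out $Y'$, the action and sufficiently long jets of these parameters over a variety over $\overline\F_p$. Over a dense open subset, the fibers are connected $G$-covers with the same genus and local monodromy. After shrinking this subset, they also have the same Newton polygon \cite[\S2.3]{KatzSlope}. Any closed point of it gives the required cover. \qed

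\subsection{Proof of Theorem \ref{thm:one}}

By \S\ref{ss:finish}, it is enough to find a connected cover of multiplicity one (and with $g'=g$, for the first part) such that $H^0(Y',T)=0$ for all $T\in\mathcal T$.

\paragraph{Characters.}
Here $\rho$ is the field $E(\zeta)$, where $\zeta$ generates the prime-to-$p$ part of the image of the character and $E$ contains the $p$-part. Multiplication by $\zeta$ on $\rho$ induces an isometry of $N$ that commutes with $\cK$, $\D$ and $G$. It acts on the complex \eqref{eq:fin} for $\gr^\gamma N$. So $H^0(Y',\gr^\gamma N)$ is the direct sum of the groups $H^0$ of the eigenspaces of $\zeta$. Each eigenspace is a submodule, and so has $\kappa=0$.

The eigenvalues of $\zeta$ on $\breve\rho$ are distinct in $k$. Hence the graded pieces of each eigenspace have dimension at most one. In particular, the set $\mathcal T'$ of all subquotients of these eigenspaces is finite.

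Among the connected covers with $m=1$ and $g'=g$, choose $Y'$ to minimize $\sum_{T\in\mathcal T'}h^0(Y',T)$. We claim that $Y'$ is generic for $\mathcal T'$. If not, take a normalized $T$ of least dimension for which it is not generic. Then \eqref{eq:good0} holds for $J=0$, and \eqref{eq:good1} holds for $J=T^{(0)}$. On the other hand, $h^0(Y',T)>\kappa(T)$ and $h^1(Y',T)>\kappa(T)-\chi(T)$. By Lemma \ref{lem:J}, some $s\in H^0(Y',T)$ has $\omega(s)\neq0$, and $\theta\neq0$. Since $T^{(0)}$ is a line and $Y'$ is irreducible, $\beta_{x,x}(s)\neq0$ for general $x$. By Proposition \ref{prop:deform}, a deformation of type II lowers the sum. This is a contradiction.

\paragraph{Irreducible reduction.}
We may take every $w_j$ to be $w_\Lambda$. Each $T\in\mathcal T$ is then $k\otimes\overline\Lambda$ in degree $0$, with $\chi(T)=0$. Among the connected covers with $m=1$, choose $Y'$ to minimize $\sum_{T\in\mathcal T}h^0(Y',T)$. Suppose that $h^0(Y',T)=h^1(Y',T)>0$ for some $T$. Choose $s\neq0$ in $H^0(Y',T)$ and a nonzero linear form $\varphi$ on $H^1(Y',T)$.

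By Lemma \ref{lem:J}, we have $\omega(s)\neq0$ and $\theta$ is surjective. By Serre duality, $\varphi\circ\theta$ is a nonzero invariant element $\omega'\in T^\vee\otimes\Omega^1_\cA$. As $T$ is irreducible, $\omega(s)$ and $\omega'$ give embeddings of $T^\vee$ and $T$ in $\Omega^1_\cA$. Their contraction is a nonzero invariant tensor
\[
\Xi\in T^\vee\otimes T\subset\Omega^1_\cA\otimes_k\Omega^1_\cA ,
\]
whose value at $(x,y)$ is $\varphi(\beta_{x,y}(s))$. By minimality and Proposition \ref{prop:deform} for a single handle, $\beta_{x,y}+\beta_{y,x}=0$ whenever $\pi(x)\neq\pi(y)$. So $\Xi$ is skew-symmetric. The images of $T^\vee$ and $T$ therefore coincide, and $\Xi\in T^\vee\otimes T^\vee$ is a nonzero invariant skew-symmetric form on $k\otimes\overline\Lambda$. This contradicts the hypothesis. All larger values of $g'$ are reached by attaching handles. \qed

\subsection{Proof of Corollary \ref{cor:char}}

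Take $E=\Q_p(\psi)$. Then $\rho$ has dimension one, so $HP(\psi)$ is the polygon of Theorem \ref{thm:lattice}. The characters on $\mathbb P^1$ with a single branch point and local character $\psi_Q$ are exactly the Katz--Gabber extensions of $\psi_Q$. Their $L$-functions have degree $s_Q-1$, and by the Deuring--Shafarevich formula they have no slopes $0$ or $1$. Theorems \ref{thm:lattice} and \ref{thm:one} in genus zero show that $S_Q(\psi)$ is the lowest of their Newton polygons.

The characters $\psi$ and $\psi^{-1}$ are conjugate over $\Q_p$, so $NP(\psi)$ and each $S_Q(\psi)$ are symmetric. Hence $a_0=a_1$. The degree of $L(\psi,s)$ is $2g-2+\sum(s_Q+1)$, which gives $a_0=g-1+b$. Theorems \ref{thm:lattice} and \ref{thm:one} in genus $g$ complete the proof. \qed

\begin{thebibliography}{99}
\bibitem{Blache} R. Blache, \emph{Generic ordinarity for abelian coverings of the projective line}, arXiv:2607.21033.
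\bibitem{BF} R. Blache and \'E. F\'erard, \emph{Newton stratification for polynomials: the open stratum}, J. Number Theory 123 (2007).
\bibitem{BP} J. Booher and R. Pries, \emph{Realizing Artin--Schreier covers of curves with minimal Newton polygons in positive characteristic}, arXiv:2003.09027.
\bibitem{Bouw} I. Bouw, \emph{The $p$-rank of ramified covers of curves}, Compositio Math. 126 (2001).
\bibitem{Ekeland} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974).
\bibitem{Fay} J. Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.
\bibitem{FR} M. Fortin and C. Reutenauer, \emph{Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank}, S\'em. Lothar. Combin. 52 (2004), B52f.
\bibitem{HS} D. Harbater and K. Stevenson, \emph{Patching and thickening problems}, J. Algebra 212 (1999).
\bibitem{Hirai} H. Hirai, \emph{Computing the degree of determinants via discrete convex optimization on Euclidean buildings}, arXiv:1805.11245.
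\bibitem{Illusie} L. Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
\bibitem{IQS} G. Ivanyos, Y. Qiao and K. V. Subrahmanyam, \emph{Constructive non-commutative rank computation is in deterministic polynomial time}, Comput. Complexity 27 (2018); arXiv:1512.03531.
\bibitem{KatzSlope} N. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).
\bibitem{KatzLG} N. Katz, \emph{Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier 36 (1986).
\bibitem{Kock} B. K\"ock, \emph{Galois structure of Zariski cohomology for weakly ramified covers of curves}, Amer. J. Math. 126 (2004).
\bibitem{KM1} J. Kramer-Miller, \emph{$p$-adic estimates of exponential sums on curves}, Algebra Number Theory 15 (2021).
\bibitem{KM2} J. Kramer-Miller, \emph{$p$-adic estimates of abelian Artin $L$-functions on curves}, arXiv:2006.04936.
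\bibitem{KMU} J. Kramer-Miller and J. Upton, \emph{Newton polygons of sums on curves I: local-to-global theorems}, arXiv:2110.08656.
\bibitem{LLSTT} K.-F. Lai, I. Longhi, T. Suzuki, K.-S. Tan and F. Trihan, \emph{On the $\mu$-invariants of abelian varieties over function fields of positive characteristic}, arXiv:1909.00511.
\bibitem{Langton} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
\bibitem{LMS} Y. Lin, E. Mantovan and D. Singhal, \emph{Abelian covers of $\mathbb P^1$ of $p$-ordinary Ekedahl--Oort type}, arXiv:2303.13350.
\bibitem{LW} C. Liu and D. Wei, \emph{The $L$-functions of Witt coverings}, Math. Z. 255 (2007).
\bibitem{Raynaud} M. Raynaud, \emph{Rev\^etements des courbes en caract\'eristique $p>0$ et ordinarit\'e}, Compositio Math. 123 (2000).
\bibitem{Serre} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico, 1958.
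\bibitem{Ulmer} D. Ulmer, \emph{On the Brauer--Siegel ratio for abelian varieties over function fields}, arXiv:1806.01961.
\bibitem{Venjakob} O. Venjakob, \emph{A non-commutative Weierstrass preparation theorem and applications to Iwasawa theory}, J. Reine Angew. Math. 559 (2003).
\bibitem{Zhu} H. J. Zhu, \emph{$p$-adic variation of $L$ functions of one variable exponential sums, I}, Amer. J. Math. 125 (2003).
\end{thebibliography}

\end{document}
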